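\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Steklov isospectral hyperbolic surfaces]
{A trace formula for the Dirichlet-to-Neumann operator and Steklov isospectral hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Steklov spectrum of a compact oriented hyperbolic surface with geodesic boundary determines its genus, as well as the lengths and multiplicities of all billiard trajectories that are normal to the boundary at both ends. It follows that only finitely many such surfaces have a given Steklov spectrum, and that a generic one is determined by its spectrum. These are Steklov counterparts of the theorems of Huber, McKean, and Wolpert. The proof rests on a trace formula in complex time. Its terms are closed geodesics of the double, deformed by earthquakes and bending along the boundary.
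\end{abstract}
\maketitle

\section{Statement of results}

Let $M$ be a compact connected oriented hyperbolic surface with nonempty geodesic boundary $\Gamma$. We call such an $M$ a \emph{bordered surface}. The \emph{Dirichlet-to-Neumann operator} $\Lambda$ sends a function on $\Gamma$ to the outward normal derivative of its harmonic extension. Its eigenvalues form the \emph{Steklov spectrum} of $M$; see the survey \cite{CGGS}. If $|D|$ is the square root of the Laplacian of $\Gamma$, then $K=\Lambda-|D|$ is smoothing. Girouard, Parnovski, Polterovich, and Sher showed that the spectrum determines the number and the lengths of the components of $\Gamma$ \cite[Theorem 1.7]{GPPS}. The eigenvalues of $\Lambda$ and $|D|$ are in fact exponentially close \cite{PST}, so no term of an asymptotic expansion in powers can detect the genus (cf.\ \cite{LS}).

One invariant that does see the interior is the determinant of $\Lambda$, which Guillarmou and Guillop\'e expressed through Selberg zeta functions \cite{GG} (see also \cite{KK}). Wentworth \cite{Wen} used a gluing formula for it to prove that Steklov isospectral families of bordered surfaces of genus zero are precompact. He also showed that the associated height function is not proper in any positive genus. Jin and Wang \cite{JW} extended the analysis of the determinant and proved compactness for isospectral planar domains, the simply connected case being due to Jollivet and Sharafutdinov \cite{JS}.

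How many bordered surfaces can have the same Steklov spectrum? For the Laplacian on closed hyperbolic surfaces the answer is classical. The spectrum determines the genus and the length spectrum \cite{Hub}, isospectral sets are finite \cite{McK}, and a generic surface has no isospectral partner \cite{Wol}. We prove all three statements for $\Lambda$, with no restriction on the topology. The information is carried by the exponentially small corrections to the eigenvalues, and we recover it from the analytic continuation of
\begin{equation}\label{eq:F}
F(t)=\frac1t\left(\tr e^{-it\Lambda}-\tr e^{-it|D|}\right),\qquad \im t<0 .
\end{equation}
By \cite{GPPS}, the function $F$ depends only on the Steklov spectrum.

We first describe the trace formula. Let $X$ be the double of $M$. In the upper half-plane $\HH$, let $\gamma=i\R_+$, oriented upward, and put $B(s)=\operatorname{diag}(e^{s/2},e^{-s/2})$. The letter $c$ denotes a component of $\Gamma$ together with either of its orientations, and $b_c$ is its length. Fix holomorphic locally isometric coverings $\pi_c:\HH\to X$ such that $x\mapsto\pi_c(ie^x)$ parametrizes $c$. Let $G_{cc'}$ be the set of $g\in SL_2(\R)$ with \emph{positive entries} such that $\pi_c\circ g=\pi_{c'}$. A \emph{word} $w$ with $k$ letters is a sequence $g_i\in G_{c_ic_{i+1}}$, $i\in\Z/k$, taken up to the equivalence
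\[
g_i\sim B(n_ib_{c_i})\,g_i\,B(-n_{i+1}b_{c_{i+1}}),\qquad n\in\Z^k .
\]
Set
\[
Z_w(s)=\tr\bigl(B(s_1)g_1\cdots B(s_k)g_k\bigr),\qquad |w|=Z_w(0)>2 .
\]
Geometrically, $w$ is a closed geodesic of $X$ on which $k$ crossings with $\Gamma$ have been marked. The real and imaginary parts of $s_i$ are an earthquake and a bending at the $i$-th crossing. Let $\Psi(Z)=(1-4/Z^2)^{-1/2}$ be the branch on $\C\setminus[-2,2]$ with $\Psi(\infty)=1$, and let $\Delta_k=\{u\in\R^k: u_i\ge0,\ \sum u_i=1\}$. For $t$ near $0$, define
\[
F_w(t)=\int_{t\Delta_k}\partial_1\cdots\partial_k\,\Psi(Z_w(s))\,ds,\qquad ds=ds_1\cdots ds_{k-1}.
\]
For $k=1$ the integral means evaluation at $s_1=t$.

\begin{theorem}\label{thm:trace}
The function $F$ extends holomorphically across the real axis. Given $x_0>0$ and $0<\lambda_0<\pi$, for all sufficiently large $R$ the germ at $t=0$ of
\[
F(t)-\sum_{|w|\le R}\frac{2^{k(w)-1}}{k(w)}\,F_w(t)
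\]
extends holomorphically to a neighborhood of the rectangle $|\re t|\le x_0$, $0\le\im t\le\lambda_0$. Here $k(w)$ is the number of letters, and the sum is finite.
\end{theorem}

Expansions in multiple reflections with complex lengths go back to Balian and Bloch \cite{BB}. In the present case the singularities on the imaginary axis turn out to come from a particular class of orbits. For $\ell>0$, let $m_M(\ell)$ be the number of points of $\Gamma$ such that the billiard trajectory leaving that point normally meets $\Gamma$ normally at time $\ell$. We call $m_M$ the \emph{billiard orthospectrum}. It is finite and has discrete support. It differs from Basmajian's orthospectrum \cite{Bas} in that reflections are allowed.

The leading coefficient of a singularity of $F$ depends on the intermediate reflections, so we measure multiplicities in another way. Suppose that for small $x>0$,
\begin{equation}\label{eq:germ}
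f(t_0+x)=h(x)+\sum_{n\ge0}a_nx^{n-3/2},
\end{equation}
where $h$ is holomorphic at $0$ and the series converges. Let $f_p$ be the result of integrating the series termwise $p$ times. If, for some $p\ge2$, $f_p$ continues analytically along $x>0$ and $(p-1)!\,x^{1-p}f_p(x)$ has a limit as $x\to+\infty$, we call this limit the \emph{index} of $f$ at $t_0$. It does not depend on $p$ and is linear in $f$. Write $\gd\ell=\arccos(1/\cosh\ell)$.

\begin{theorem}\label{thm:poisson}
The function $F$ continues analytically along the right side of the segment $(0,i\pi)$. For all sufficiently large $\ell$, this continuation has the form \eqref{eq:germ} at $t_0=2i\gd\ell$, and its index there is $2m_M(\ell)$.
\end{theorem}

The threshold for $\ell$ depends on $M$. A comparison with the heat kernel of $X$ removes it, and gives our main result.

\begin{theorem}\label{thm:huber}
Steklov isospectral bordered surfaces have the same billiard orthospectrum, the same area, and the same genus.
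\end{theorem}

\begin{theorem}\label{thm:finite}
Up to isometry, only finitely many bordered surfaces have a given Steklov spectrum.
\end{theorem}

\noindent
This replaces the precompactness in \cite{Wen} by finiteness, and it holds in every genus. Uniqueness cannot be expected, because Sunada's method applies to the Steklov problem \cite{GHW}. (Isospectral planar domains also exist \cite{HST}.) The next theorem shows that isospectral pairs of bordered surfaces are exceptional.

\begin{theorem}\label{thm:generic}
Let $\mathcal T$ be the Teichm\"uller space of bordered surfaces of a given topological type, with variable boundary lengths. There is a countable union $\mathcal V$ of proper real analytic subsets of $\mathcal T$ such that any bordered surface Steklov isospectral to some $M\in\mathcal T\setminus\mathcal V$ is isometric to $M$.
\end{theorem}

Finiteness and generic rigidity for the usual orthospectrum are due to Masai and McShane \cite{MM} and Le Quellec \cite{LQ}; see also \cite{BS}. Our passage from Theorem \ref{thm:huber} to Theorems \ref{thm:finite} and \ref{thm:generic} follows the same general strategy, which comes from \cite{McK,Wol}. The new work is in Theorems \ref{thm:trace} and \ref{thm:poisson}, proved in Sections \ref{sec:trace} and \ref{sec:sing}. Both use estimates for $Z_w$ which are collected in Section \ref{sec:matrices}. That section does not depend on Sections \ref{sec:trace}--\ref{sec:further}.

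\section{The trace formula}\label{sec:trace}

\subsection{Preliminary remarks on traces}
Fix $\theta<\theta_1<\pi/2$ with $2\theta>\lambda_0$. We use matrices indexed by pairs $(c,\xi)$ with $\xi\in(2\pi/b_c)\Z$, and omit $c$ from the notation. A matrix $A$ is \emph{admissible} if, for some $C,\kappa>0$,
\[
|A(\xi,\eta)|\le C\exp\bigl(-\theta\bigl||\xi|-|\eta|\bigr|-\kappa(|\xi|+|\eta|)\bigr).
\]
It is \emph{negligible} if $|A(\xi,\eta)|\le Ce^{-(\theta+\kappa)(|\xi|+|\eta|)}$. Negligible matrices are admissible. Put
\[
\langle A_1,\dots,A_k\rangle(t)=\int_{t\Delta_k}\ \sum_{\xi_1,\dots,\xi_k}\ \prod_{i\in\Z/k}e^{-is_i\xi_i}A_i(\xi_i,\xi_{i+1})\,ds .
\]

\begin{lemma}\label{lem:cyc}
Let $A_1,\dots,A_k$ be admissible with constants $C,\kappa$. Then $\langle A_1,\dots,A_k\rangle$ is holomorphic for $|\im t|<\kappa$, and the part of the sum with all $\xi_i<0$ is holomorphic for $\im t>-\kappa$. If some $A_i$ is negligible with these constants, or if $k\kappa\ge2\theta$, then $\langle A_1,\dots,A_k\rangle$ is holomorphic for $|\im t|<2\theta$. In that case it is bounded by $C_1^k|t|^{k-1}/(k-1)!$, with $C_1$ independent of $k$.
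\end{lemma}

\begin{proof}
Let $a$ and $b$ be the minimum and maximum of the $|\xi_i|$. On $t\Delta_k$ the exponentials contribute at most $e^{b|\im t|}$. They contribute at most $1$ if $\im t\ge0$ and all $\xi_i<0$. Since the indices form a cycle, $\sum\bigl||\xi_i|-|\xi_{i+1}|\bigr|\ge2(b-a)$. Hence the product of the entries is at most $C^k\exp(-2\theta(b-a)-2\kappa\sum|\xi_i|)$. A negligible factor improves this by $e^{-2\theta a}$. If instead $k\kappa\ge2\theta$, then $\kappa\sum|\xi_i|\ge2\theta a$. In both cases the product is at most $C^k\exp(-2\theta b-\kappa\sum|\xi_i|)$.
\end{proof}

Index the entries of $2\times2$ matrices by signs. For $g\in SL_2(\R)$ with positive entries and $\xi,\eta\in\R$, set
\[
\phi_g(v)=\log\frac{g_{++}e^v+g_{+-}}{g_{-+}e^v+g_{--}},\qquad
C_g(\xi,\eta)=\int_\R e^{-i\xi\phi_g(v)+i\eta v}\phi_g'(v)\,dv .
\]
The last formula below is the familiar trace of a holomorphic contraction (cf.\ \cite{Rue}).

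\begin{lemma}\label{lem:C}
For $0<\beta<\pi$ there is $\beta'<\beta$ such that $|C_g(\xi,\eta)|\le Ce^{\beta'|\xi|-\beta|\eta|}$. When $\xi\eta\le0$ one may take $\beta'=0$. Moreover $C_{B(s)g}(\xi,\eta)=e^{-is\xi}C_g(\xi,\eta)$, and
\[
\int_\R C_g(\xi,\eta)C_h(\eta,\zeta)\frac{d\eta}{2\pi}=C_{gh}(\xi,\zeta),\qquad
\int_\R C_g(\xi,\xi)\frac{d\xi}{2\pi}=\frac{\Psi(\tr g)-1}2 .
\]
\end{lemma}

\begin{proof}
The function $\phi_g$ is holomorphic for $|\im v|<\pi$, and $\phi_g'$ decays exponentially in closed substrips. On $\im v=\beta$,
\[
\im\phi_g(v)=\arg(e^v+g_{+-}/g_{++})-\arg(e^v+g_{--}/g_{-+})
\]
lies in $(0,\beta)$ and tends to $0$ at both ends. Let $\beta'$ be its maximum. Moving the contour to $\im v=\beta\operatorname{sgn}\eta$ gives the bounds. The formula for $C_{B(s)g}$ is immediate, and the composition law is Fourier inversion.

For the trace, use the contour $\im v=\pi/2$ when $\xi>0$ and $\im v=-\pi/2$ when $\xi<0$, and integrate in $\xi$ first. The result is $\frac1{2\pi i}\oint\phi_g'(v)(v-\phi_g(v))^{-1}dv$ around the strip between these lines. The only pole is the attracting fixed point, where $\phi_g'=e^{-L}$ and $\tr g=2\cosh(L/2)$. The residue is $(e^L-1)^{-1}=(\Psi(\tr g)-1)/2$.
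\end{proof}

For $g\in G_{cc'}$, define a matrix with rows $(c,\xi)$ and columns $(c',\eta)$ by
\[
K_g(\xi,\eta)=2\xi\,(b_cb_{c'})^{-1/2}e^{\pi(|\eta|-|\xi|)/2}C_g(\xi,\eta).
\]
It depends only on the double coset of $g$ under $B(b_c\Z)\times B(b_{c'}\Z)$. Lemma \ref{lem:C} with $\beta=\pi/2\pm\theta_1$ shows that $K_g$ is admissible, and that its part with $\xi\eta\le0$ is negligible. Let $K_g^+$ be its part with $\xi,\eta>0$.

\subsection{The matrix of the Dirichlet-to-Neumann operator}
Identify $\HH$ with the strip $|\im z|<\pi/2$ by $z\mapsto ie^z$. Then $\gamma$ is the real axis, and the points at distance $r$ to its left have $\im z=\gd r$. We may assume that reversing the orientation of $c$ replaces $\pi_c(z)$ by $\pi_c(-z)$. Let $\varepsilon_c=1$ if $c$ has the boundary orientation of $M$, and $\varepsilon_c=-1$ otherwise. Consider the functions $e_{c,\xi}=\varepsilon_cb_c^{-1/2}e^{-i\xi x}$ on $c$, where either $\xi>0$, or $\xi=0$ and $\varepsilon_c=1$. They form an orthonormal basis of $L^2(\Gamma)$, and $|D|e_{c,\xi}=\xi e_{c,\xi}$. Put $K(\xi,\eta)=(Ke_{c,\xi},e_{c',\eta})$, extended by zero to the other indices.

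\begin{lemma}\label{lem:K}
For every sufficiently large finite set $\mathcal A$ of double cosets in $\bigsqcup G_{cc'}$, the matrix $K-\sum_{g\in\mathcal A}K_g^+$ is negligible.
\end{lemma}

\begin{proof}
Extend the Dirichlet Green function $G$ of $M$ to $X\times X$ by odd reflection in each variable. The bidifferential $4\partial_z\partial_{z'}G\,dz\,dz'$ is holomorphic off the diagonal. Near the diagonal, in any local coordinate, its coefficient is $-\pi^{-1}(z-z')^{-2}$ plus a holomorphic function. On $\Gamma\times\Gamma$, in the boundary orientation, this coefficient equals $-\partial_n\partial_{n'}G$, which is the kernel of $\Lambda$ off the diagonal. The kernel of $|D|$ on a circle of length $b$ is $-\pi^{-1}\sum_n(x-y-nb)^{-2}$.

Let $\mathcal K(x,y)$ be $\varepsilon_c\varepsilon_{c'}$ times the kernel of $K$ on $c\times c'$. It follows that $\mathcal K$ extends meromorphically to the product of the two strips. Its poles are the graphs $z=g(z')$ of those $g\in PSL_2(\R)$ for which $\pi_c\circ g=\pi_{c'}$ and $g\gamma$ is disjoint from $\gamma$. The polar part along such a graph is that of
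\[
k_g(z,z')=-\frac{g'(z')}{4\pi\sinh^2\frac12(z-g(z'))}.
\]
In terms of the hyperbolic distance $d$,
\[
|k_g(z,z')|^{-1}=4\pi\cos(\im z)\cos(\im z')\sinh^2\tfrac12d(z,gz').
\]
So $k_g=O(e^{-|\re z|-|\re z'|})$ at infinity in closed substrips, and $k_g$ can be summed over a double coset. Only finitely many double cosets have poles in $|\im z|,|\im z'|\le\theta_1$. Subtracting from $\mathcal K$ the sums over these, and over any finite number of others, leaves a periodic holomorphic function on that region. Its contribution to $K(\xi,\eta)$ is negligible. The double coset of $g$ contributes $(b_cb_{c'})^{-1/2}\hat k_g(\xi,\eta)$, where
\[
\hat k_g(\xi,\eta)=\iint_{\R^2}e^{-i\xi x+i\eta y}k_g(x,y)\,dx\,dy,\qquad \xi,\eta\ge0 .
\]

Move the contours to $\im z=-\alpha$, $\im z'=\alpha$, with $\alpha$ increasing from $0$ to $\theta_1$. A pole would give a point lying to the right of $\gamma$ and to the left of $g\gamma$, at equal distances from the two. This is possible only if $g\gamma$ lies to the right of $\gamma$ and $\gamma$ lies to the left of $g\gamma$. That is the condition that the entries of $g$ have the same sign. All other $g$ therefore give negligible contributions.

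Finally let $g\in G_{cc'}$. The function $k_g(\cdot,y)$ has period $2\pi i$, with one double pole in $-2\pi<\im z<0$. The residue theorem gives
\[
(1-e^{-2\pi\xi})\int_\R e^{-i\xi x}k_g(x,y)\,dx=2\xi\,g'(y)e^{-i\xi g(y)} .
\]
Since $g(y)=\phi_g(y+i\pi/2)-i\pi/2$, we get
\[
\hat k_g(\xi,\eta)=\frac{2\xi}{1-e^{-2\pi\xi}}\,e^{\pi(\eta-\xi)/2}C_g(\xi,\eta).
\]
By Lemma \ref{lem:C}, replacing the first factor by $2\xi$ and discarding the entries with $\xi\eta=0$ are negligible changes.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trace}}
The operator $K$ is trace class. In the Dyson series for $e^{-it\Lambda}$, take the trace and average over cyclic permutations. This gives
\[
F(t)=\sum_{k\ge1}\frac{(-i)^k}{k}\,\langle \underbrace{K,\dots,K}_{k}\rangle(t).
\]
By Lemmas \ref{lem:cyc} and \ref{lem:K}, $F$ extends across the real axis. For large $k_0$, the terms with $k>k_0$ have a sum that is holomorphic for $|\im t|<2\theta$. In the other terms we may replace $K$ by $\sum_{\mathcal A}K_g^+$, with errors holomorphic in the same strip. We may then replace $K_g^+$ by $K_g$. Indeed, each added term has either all $\xi_i<0$, or some $\xi_i\xi_{i+1}\le0$ and hence a negligible factor. So the errors are holomorphic near the rectangle.

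Choose representatives $g_i\in G_{c_ic_{i+1}}$ of elements of $\mathcal A$. The words with letters in these double cosets are listed exactly once by $w(n)=(B(n_ib_{c_i})g_i)_i$, $n\in\Z^k$. For real $s$, Poisson summation and Lemma \ref{lem:C} give
\begin{align*}
\sum_{\xi}\prod_ie^{-is_i\xi_i}K_{g_i}(\xi_i,\xi_{i+1})
&=\sum_{n\in\Z^k}\int_{\R^k}\prod_i2\xi_i\,e^{-i(s_i+n_ib_{c_i})\xi_i}C_{g_i}(\xi_i,\xi_{i+1})\frac{d\xi_i}{2\pi}\\
&=\tfrac12(2i)^k\sum_{n\in\Z^k}\partial_1\cdots\partial_k\Psi(Z_{w(n)}(s)).
\end{align*}
Poisson summation applies because the integrand and its Fourier transform both decay exponentially (see Lemma \ref{lem:size}). Thus, up to a function holomorphic near the rectangle, $F$ is the sum of $2^{k-1}F_w/k$ over all words with $k\le k_0$ letters from $\mathcal A$.

Let $t$ be near the rectangle. By Lemma \ref{lem:size}, $\re Z_w(s)\ge c_0|w|$ on a small neighborhood of $t\Delta_k$, where $c_0>0$ depends only on $x_0$ and $\lambda_0$. Take $R\ge4/c_0$. If $|w|>R$, then Cauchy's estimates show that $F_w$ is holomorphic near the rectangle and is $O_k(|w|^{-2})$ there. By Lemma \ref{lem:size} again, these bounds are summable over $n\in\Z^k$, and only finitely many words have $|w|\le R$. Choosing $\mathcal A$ and $k_0$ large enough to include those words completes the proof. \qed

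\section{Singularities of $F$}\label{sec:sing}

\subsection{Arbitrary words}
For $k\ge2$, any $j$, and $\varphi$ holomorphic near $0$, we have
\begin{equation}\label{eq:face}
\int_{t\Delta_k}\partial_j\varphi\,ds=\frac d{dt}\int_{t\Delta_k}\varphi\,ds-\int_{t\Delta_{k-1}}\varphi|_{s_j=0}\,ds .
\end{equation}
Put $I_w(t)=\int_{t\Delta_k}\Psi(Z_w(s))\,ds$. For $\emptyset\ne J\subset\Z/k$, setting $s_j=0$ for $j\notin J$ multiplies adjacent letters together. This gives a word $w_J$ with $\#J$ letters and $|w_J|=|w|$. Iterating \eqref{eq:face} yields
\begin{equation}\label{eq:FI}
F_w=\sum_{J\ne\emptyset}(-1)^{k-\#J}\,\partial_t^{\#J}I_{w_J}.
\end{equation}

The next lemma is a case of a standard fact about integrals of algebraic functions (cf.\ \cite{Nil}).

\begin{lemma}\label{lem:nilsson}
For each $w$ there is a closed discrete set $E_w\subset\C$ such that $F_w$ continues analytically along every path from $0$ that afterwards avoids $E_w$.
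\end{lemma}

\begin{proof}
The germs with this property are closed under sums, differentiation, and multiplication by entire functions. They are also closed under solving inhomogeneous linear differential equations with entire coefficients.

Let $\mathcal R$ be the ring obtained from $\C[e^{\pm s_1/2},\dots,e^{\pm s_k/2}]$ by adjoining $(Z_w^2-4)^{-1/2}$. We show by induction on $k$ that $\int_{t\Delta_k}\varphi\,ds$ has the property for every $\varphi\in\mathcal R$. The case $k=1$ is clear. Let $y=e^{(s_1+\dots+s_k)/2}$. The quotient of $\mathcal R\otimes_{\C[y]}\C(y)$ by the images of the $\partial_j-\partial_k$ is the top de Rham cohomology of a smooth affine variety over $\C(y)$. It is finite dimensional by \cite{Gro}. Hence there is a relation
\[
\sum_ap_a(y)\,\partial_k^a\varphi=\sum_{j<k}(\partial_j-\partial_k)\psi_j,\qquad\psi_j\in\mathcal R,
\]
with polynomials $p_a$ not all zero. Integrate it and use \eqref{eq:face}. We find that $\sum p_a(e^{t/2})\partial_t^a$, applied to $\int_{t\Delta_k}\varphi\,ds$, is a combination with entire coefficients of derivatives of integrals over faces. The induction hypothesis applies to these.
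\end{proof}

\subsection{Words of large trace}
We use the probability measures $\PP_s$ on $\epsilon\in\{\pm1\}^k$ defined in Section \ref{sec:matrices}. They satisfy
\begin{equation}\label{eq:E}
Z_w(s+s')=Z_w(s)\,\E_s\,e^{\epsilon\cdot s'/2},\qquad s\in\R^k,\ s'\in\C^k .
\end{equation}
Write $\E=\E_0$ and $\mu_j=\E\epsilon_j$. We call $j$ \emph{balanced} if $\mu_j=0$. Let $e_j$ be the vertices of $\Delta_k$. For $u\in\Delta_k$ put
\[
Y_j(u)=\sum_{i:\,\epsilon_i\ne\epsilon_j}u_i,\qquad\text{so that}\qquad \epsilon\cdot(u-e_j)=-2\epsilon_jY_j(u).
\]

\begin{proposition}\label{prop:long}
There is $R_0$ such that the following holds whenever $|w|>R_0$. Let $t_w=2i\arccos(2/|w|)$. Then $I_w$ continues holomorphically along the right side of $(0,i\pi)$, and across every point of this segment other than $t_w$. Near $t_w$ it is the sum of a holomorphic function and of one function $S_j$ for each balanced $j$. The product $(t-t_w)^{3/2-k}S_j(t)$ is holomorphic at $t_w$. Moreover, $S_j$ continues analytically along $t_w+(0,\infty)$, and
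\begin{equation}\label{eq:S}
S_j(t_w+x)\sim\frac{x^{k-1}}{(k-1)!}\qquad(x\to+\infty).
\end{equation}
\end{proposition}

\begin{proof}
For $k=1$ we have $I_w=\Psi\bigl(|w|(\cosh\frac t2+\mu_1\sinh\frac t2)\bigr)$. The assertions follow directly, with $S_1=I_w$ if $\mu_1=0$. So let $k\ge2$. Constants in $O(\cdot)$ depend only on $M$, unless they carry the subscript $w$.

\medskip\noindent\textbf{Step 1.} We deform the simplex. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[\frac34,1]$. Put $a_j=-1$ if $\mu_j\ge0$ and $a_j=1$ if $\mu_j<0$, and define
\[
s(u,t)=tu+\sum_ja_j\chi(u_j)(u-e_j),\qquad u\in\Delta_k .
\]
Then $\sum s_i=t$, and $s_i=0$ whenever $u_i=0$. For real $t$, scaling the second term to zero is a homotopy with the same two properties. It stays in $\R^k$, where $Z_w>2$. By Stokes' theorem and analyticity, for $t$ near $0$,
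\begin{equation}\label{eq:deformed}
I_w(t)=\int_{\Delta_k}s(\cdot,t)^*\bigl(\Psi(Z_w)\,ds\bigr).
\end{equation}

Fix a small $\delta>0$, and let $t=x+i\lambda$ with $0\le x\le\delta$ and $0\le\lambda\le\pi$. Then $\im s=\lambda u$ and $Z_w(\re s)\ge|w|/e$. If $R_0$ is large, Lemma \ref{lem:vertex} gives $|Z_w(s)|>2$, except when
\begin{equation}\label{eq:near}
\pi-\lambda\le\delta\quad\text{and}\quad1-u_j\le\delta\ \text{ for some }j .
\end{equation}
In the region \eqref{eq:near} we have $s=te_j+(t+a_j)(u-e_j)$ and $Y=Y_j(u)\le\delta$. Also $\epsilon_je^{\epsilon_jt/2}=i+O(\delta)$. So \eqref{eq:E} gives
\begin{align*}
Z_w(s)/|w|&=\E\exp\bigl(\epsilon_j(t/2-(t+a_j)Y)\bigr)\\
&=\cosh\tfrac t2+\mu_j\sinh\tfrac t2+(\pi-ia_j+O(\delta))\,\E Y .
\end{align*}
Taking imaginary parts,
\begin{equation}\label{eq:im}
\im Z_w(s)/|w|=\sin\tfrac\lambda2\,\bigl(\sinh\tfrac x2+\mu_j\cosh\tfrac x2\bigr)+(-a_j+O(\delta))\,\E Y .
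\end{equation}
Fix $\delta$ so that the last error term is at most $1/2$. Choose $x_w\in(0,\delta]$ with $\tanh(x_w/2)<|\mu_j|$ for every unbalanced $j$. For $0\le x\le x_w$, the two terms of \eqref{eq:im} never have opposite signs. Also $\E Y>0$ unless $u=e_j$.

We conclude that $Z_w(s)\in[-2,2]$ only if $x=0$, $u=e_j$ with $j$ balanced, and $\lambda\ge\im t_w$. So \eqref{eq:deformed} continues $I_w$ along the right side of the segment. Now let $\im t_w<\lambda<\pi$. For $u$ near a balanced vertex and $t$ just to the right of $i\lambda$, the value $Z_w(s)$ is close to $|w|\cos(\lambda/2)\in(0,2)$ and lies in the upper half-plane. Since $\Psi$ continues across $(0,2)$ from above, $I_w$ is regular at $i\lambda$. Finally, the part of \eqref{eq:deformed} outside arbitrarily small neighborhoods of the balanced vertices is regular at $t_w$.

\medskip\noindent\textbf{Step 2.} We locate the branch points near a balanced vertex $e_j$. Let $v\in\Delta_k$ with $v_j=0$, and let $Y=Y_j(v)\in[0,1]$. Then
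\[
Z(\rho,t):=Z_w(te_j+\rho(v-e_j))=P(\rho)e^{t/2}+Q(\rho)e^{-t/2},
\]
where
\[
P=|w|\,\E[1_{\epsilon_j=1}e^{-\rho Y}],\qquad Q=|w|\,\E[1_{\epsilon_j=-1}e^{\rho Y}].
\]
Let $N$ be a large constant. By Lemma \ref{lem:balanced}, we can choose $R_0$ so that $PQ\ge N^2$ for all $\rho\ge0$.

Put $T=\log(Q/P)$, so that $T(0)=0$. The events $\{\epsilon_j=1,Y=0\}$ and $\{\epsilon_j=-1,Y=1\}$ have probabilities bounded below independently of $v$. Hence $T(\rho)=\rho+O_w(1)$ for $\rho\ge0$. At the real point $s=T(\rho)e_j+\rho(v-e_j)$ we have $\E_s\epsilon_j=0$. Lemma \ref{lem:corr} then gives
\[
T'(\rho)=2\,\E_sY\in[2q_0,2]\qquad(\rho\ge0).
\]

If $\rho$ is real and $|\rho'-\rho|\le\frac12$, then $|P(\rho')/P(\rho)-1|\le e^{1/2}-1<1$, and likewise for $Q$. So $\log P$ and $\log Q$ are holomorphic on the $\frac14$-neighborhood of $[0,\infty)$, with first and second derivatives $O(1)$. On this neighborhood, $\vartheta=\arcsin(PQ)^{-1/2}$ and $\vartheta'$ are $O(1/N)$. Define
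\[
\Phi=T+i\pi-2i\vartheta,\qquad d=t-\Phi(\rho).
\]
Then $\Phi(0)=t_w$. From $Z=2\sqrt{PQ}\cosh\frac12(t-T)$ we obtain
\begin{equation}\label{eq:factor}
Z(\rho,t)-2=2\sinh\tfrac d2\,\Bigl(\tanh\tfrac d4+i\sqrt{PQ-1}\Bigr).
\end{equation}
For $\re\rho\ge0$ and $|\im\rho|<\frac14$, we have
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi'(\rho)&=T'(\re\rho)+O(|\im\rho|+1/N),\\
\im\Phi(\rho)&=\pi+T'(\re\rho)\im\rho+O(|\im\rho|^2+1/N).
\end{aligned}
\end{equation}
In particular $\Phi'(0)\ne0$. Let $r=r_v(t)$ be the local inverse of $\Phi$ with $r_v(t_w)=0$.

\medskip\noindent\textbf{Step 3.} We extract the singular part at $t_w$. The contribution of a small neighborhood $\{1-u_j\le\delta'\}$ to \eqref{eq:deformed} is
\[
\int_{\Delta_{k-1}}dv\int_0^{\rho_1}\rho^{k-2}\,\Psi(Z(\rho,t))\,d\rho,\qquad\rho_1=(t-1)\delta' .
\]
By \eqref{eq:factor}, $\Psi(Z)=(r-\rho)^{-1/2}h_v(\rho,t)$, where $h_v$ is holomorphic near $(0,t_w)$ uniformly in $v$. Take $t=t_w+x$ with $x>0$ small. Then $r$ lies close to the positive real direction, so it is not on the segment $[0,\rho_1]$. Apply Cauchy's theorem to the triangle with vertices $0,r,\rho_1$. The substitution $\rho=r+y(\rho_1-r)$ shows that the integral from $r$ to $\rho_1$ is holomorphic at $t_w$. What remains is
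\begin{equation}\label{eq:Sdef}
S_j(t)=\int_{\Delta_{k-1}}r^{k-1}\int_0^1y^{k-2}\,\Psi(Z(yr,t))\,dy\,dv ,
\end{equation}
with $\Psi$ continued from its principal value at $y=0$. Since $r$ has a simple zero at $t_w$, this is $(t-t_w)^{k-3/2}$ times a holomorphic function.

\medskip\noindent\textbf{Step 4.} We continue \eqref{eq:Sdef} along $t=t_w+x$ by solving $dr/dx=1/\Phi'(r)$. As long as $|\im r|$ stays below a small constant, \eqref{eq:Phi} shows that $\re r$ increases. Since $\im\Phi(r)=\im t_w=\pi+O(1/N)$, it also forces $\im r=O(1/N)$. For large $N$ the solution therefore exists for all $x>0$. It satisfies
\[
\im r=O(1/N),\qquad\arg r=O(1/N),\qquad r=x+O_w(1).
\]
At $\rho=yr$ with $0\le y<1$, we have $d=\Phi(r)-\Phi(yr)$. By \eqref{eq:Phi}, both $\im d$ and $\arg d$ are $O(1/N)$, and $|d|\ge q_0(1-y)|r|$. Now \eqref{eq:factor} gives $\arg(Z-2)=\pi/2+O(1/N)$ and $|Z-2|\ge|d|$. Thus $\Psi$ stays on its principal branch, and
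\[
\Psi(Z(yr,t))=1+O\bigl(((1-y)|r|)^{-1/2}\bigr).
\]
By \eqref{eq:factor}, the function $(1-y)^{1/2}\Psi(Z(yr,t))$ is holomorphic in $t$ near each point of the ray, uniformly in $y$ and $v$. So \eqref{eq:Sdef} is the analytic continuation of $S_j$. Since $\Delta_{k-1}$ has volume $1/(k-2)!$, the last estimate gives \eqref{eq:S}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}
Theorem \ref{thm:trace} and Lemma \ref{lem:nilsson} give the continuation of $F$. There are finitely many words with $|w|\le R_0$. By Lemma \ref{lem:nilsson}, there is $\lambda_1<\pi$ such that their terms are regular on $(i\lambda_1,i\pi)$.

Let $t_0=2i\gd\ell$ lie in this interval, with $2\cosh\ell>R_0$. Apply Theorem \ref{thm:trace} with $\lambda_0>\im t_0$ and $R\ge2\cosh\ell$. By \eqref{eq:FI} and Proposition \ref{prop:long}, $F$ has the form \eqref{eq:germ} at $t_0$. Only the words with $t_w=t_0$, that is $|w|=2\cosh\ell$, contribute to the singular part.

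Let $w$ be such a word. An index $j\in J$ is balanced for $w_J$ exactly when it is balanced for $w$. By \eqref{eq:S}, each balanced $j\in J$ contributes $1$ to the index of $\partial_t^{\#J}I_{w_J}$. So the index of $F_w$ is
\[
\sum_{j\text{ balanced}}\ \sum_{J\ni j}(-1)^{k-\#J}.
\]
The inner sum vanishes for $k\ge2$. Hence the index of $F$ is the number of balanced one-letter words with $|w|=2\cosh\ell$. By Lemma \ref{lem:balanced}, this number is $2m_M(\ell)$. \qed

\section{Isospectral surfaces}\label{sec:further}

\subsection{The orthospectrum and the genus}
Billiard trajectories in $M$ unfold to geodesics of $X$. So $2m_M(\ell)$ is the number of $\pi_1(X)$-orbits of ordered pairs of lifts of $\Gamma$ at distance $\ell$ from each other.

\begin{proof}[Proof of Theorem \ref{thm:huber}]
Isospectral surfaces $M$ and $M'$ have the same boundary lengths and the same function $F$. By Theorem \ref{thm:poisson}, $m_M-m_{M'}$ has finite support.

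Let $u_j$ be real orthonormal eigenfunctions of the Laplacian of $X$, with eigenvalues $\lambda_j$, and let $p_t(d)$ be the heat kernel of $\HH$. Integrate the heat kernel of $X$ over $\Gamma\times\Gamma$ and unfold:
\[
H_M(t):=\sum_je^{-t\lambda_j}\Bigl(\int_\Gamma u_j\Bigr)^2
=\operatorname{length}(\Gamma)\int_\R p_t(|x|)\,dx+2\sum_\ell m_M(\ell)\,h_t(\ell).
\]
Here $h_t(\ell)$ is the integral of $p_t(d(x,y))$ over two geodesics at distance $\ell$. Therefore
\begin{equation}\label{eq:heat}
H_M(t)-H_{M'}(t)=2\sum_\ell\bigl(m_M(\ell)-m_{M'}(\ell)\bigr)h_t(\ell),
\end{equation}
and this sum is finite. Recall that
\[
p_t(d)=\frac1{2\pi}\int_0^\infty e^{-t(1/4+r^2)}P_{-1/2+ir}(\cosh d)\,r\tanh(\pi r)\,dr,
\]
where $|P_{-1/2+ir}(\cosh d)|\le C(1+d)e^{-d/2}$. This bound is integrable over the two geodesics. So the right side of \eqref{eq:heat} is the Laplace transform of an absolutely continuous measure. The left side is the Laplace transform of an atomic one. By uniqueness, both sides vanish.

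Since $4t\log h_t(\ell)\to-\ell^2$ as $t\to0$, finitely many of the functions $h_t(\ell)$ are linearly independent. Hence $m_M=m_{M'}$. Also $H_M(t)\to\operatorname{length}(\Gamma)^2/\operatorname{area}(X)$ as $t\to\infty$, so the areas agree. The Gauss--Bonnet formula and the number of boundary components now give the genus.
\end{proof}

\subsection{Finiteness and generic rigidity}
For a given topological type, fix disjoint simple arcs $\alpha_1,\dots,\alpha_n$, $n=-3\chi(M)$, that cut $M$ into hexagons. A right-angled hexagon is determined by three alternate sides, and these can be chosen freely. So the lengths $\ell_{\alpha_i}$ of the corresponding orthogeodesics are real analytic coordinates $\mathcal T\cong\R_+^n$.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that $M_1,M_2,\dots$ are isospectral and pairwise nonisometric. By Theorem \ref{thm:huber} they have the same topological type and boundary lengths. Moreover, all distances between lifts of $\Gamma$ lie in a single set $\mathcal O$ that has finitely many elements in each bounded interval.

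We claim that the systoles of the doubles $X_i$ are bounded below. Suppose not. The collar lemma bounds the number of short primitive closed geodesics. So after passing to a subsequence, there is $\varepsilon>0$ such that $X_i$ has primitive closed geodesics of length at most $2\varepsilon$, and all their lengths tend to $0$. Let $p_i$ be a point nearest to $\Gamma$ among those with injectivity radius at most $\varepsilon$. Placing disjoint embedded disks along a shortest path from $\Gamma$ to $p_i$ bounds $d(p_i,\Gamma)$ in terms of $\varepsilon$ and the area.

We thus obtain a primitive deck transformation $h_i$ of translation length $l_i\to0$, and a lift $\gamma_i$ of $\Gamma$, such that $d(\gamma_i,h_i^a\gamma_i)$ is bounded for $a=1,2$. For large $i$, the axis of $h_i$ is not $\gamma_i$, and by discreteness the two have no common endpoint. In the hyperboloid model, let $v$ and $e$ be unit vectors dual to $\gamma_i$ and to this axis. Then $\langle v,e\rangle^2\ne1$, and
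\[
x_a:=\langle v,h_i^av\rangle=1+(1-\langle v,e\rangle^2)(\cosh al_i-1).
\]
Since $|x_a|=\cosh d(\gamma_i,h_i^a\gamma_i)$, the numbers $x_1,x_2$ range over a finite set. So does $(x_2-1)/(x_1-1)=2\cosh l_i+2$. This contradicts $0<l_i\to0$ and proves the claim.

By Mumford's compactness criterion \cite{Mum,Bus}, a subsequence of the $M_i$ converges in $\mathcal T$ for suitable markings. The coordinates $\ell_{\alpha_j}(M_i)$ converge and lie in $\mathcal O$. They are therefore eventually constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
The distance between two distinct lifts of $\Gamma$ is a positive real analytic function on $\mathcal T$. Let $\mathcal L$ be the countable set of these functions. For $\mathbf f\in\mathcal L^n$, define $\Phi_{\mathbf f}:\mathcal T\to\mathcal T$ by $\ell_{\alpha_i}\circ\Phi_{\mathbf f}=f_i$. Let $\mathcal V$ be the union of the zero sets of those functions $f\circ\Phi_{\mathbf f}-f'$, with $f,f'\in\mathcal L$, that do not vanish identically.

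Let $M\notin\mathcal V$, and let $M'$ be isospectral to $M$. By Theorem \ref{thm:huber} we may regard $M'$ as a point of $\mathcal T$, and $\mathcal L$ takes the same set of values at $M$ and at $M'$. In particular $M'=\Phi(M)$ for some $\Phi=\Phi_{\mathbf f}$. By the definition of $\mathcal V$, it follows that $\{f\circ\Phi:f\in\mathcal L\}=\mathcal L$. So each $\ell_{\alpha_i}$ is of the form $f\circ\Phi$, and $\Phi$ has a continuous left inverse. Its image is then closed, and it is open by invariance of domain. Hence $\Phi$ is a homeomorphism, and it permutes $\mathcal L$.

Suppose that $f\in\mathcal L$ has infimum $0$. An orthogeodesic of $X$ and its mirror image form a closed geodesic. When that geodesic is short it covers a simple one, on which the mirror symmetry has exactly two fixed points. So $f$ is an integer multiple of $\ell_\alpha$ for a simple arc $\alpha$ of $M$. Conversely, all such multiples lie in $\mathcal L$ and have infimum $0$.

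Distinct disjoint arcs have independent lengths, since they belong to a common hexagon decomposition. For intersecting arcs, the collar lemma gives $\inf(\ell_\alpha+\ell_{\alpha'})>0$. It follows that $\Phi$ permutes the functions $\ell_\alpha$ and induces an automorphism of the arc complex. By a theorem of Irmak and McCarthy \cite[Theorem 1.1]{IM}, every such automorphism is induced by a homeomorphism $h$ of the surface. Thus $\ell_{\alpha_i}(M')=\ell_{h(\alpha_i)}(M)$ for all $i$. So $M$ and $M'$ are assembled from the same hexagons in the same pattern.
\end{proof}

\section{Products of positive matrices}\label{sec:matrices}

\subsection{Traces as partition functions}
For $h\in SL_2(\R)$ with nonnegative entries, put $\nu(h)=h_{++}h_{--}=1+h_{+-}h_{-+}$. Then $\nu(hh')\ge\nu(h)\nu(h')$, and $\nu$ is unchanged by multiplication by $B(s)$ on either side. Each letter $g$ can be written as $B(x)A(\ell)B(y)$, where
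\[
A(\ell)=\begin{pmatrix}\cosh\frac\ell2&\sinh\frac\ell2\\ \sinh\frac\ell2&\cosh\frac\ell2\end{pmatrix},\qquad \ell=d(\gamma,g\gamma)\ge\ell_0 .
\]
Here $\ell_0>0$ is the least distance between distinct lifts of $\Gamma$. Thus $Z_w(s)=\tr\prod B(s_i+\tau_i)A(\ell_i)$ for some real $\tau_i$. For real $s$, define a probability measure on $\{\pm1\}^k$ by
\[
\PP_s(\epsilon)=Z_w(s)^{-1}\prod_{i\in\Z/k}e^{\epsilon_is_i/2}(g_i)_{\epsilon_i\epsilon_{i+1}} .
\]
Expanding the trace gives \eqref{eq:E}. In other words, $Z_w$ is the partition function of an Ising chain in a complex field, in the spirit of Lee and Yang \cite{LY}.

\begin{lemma}\label{lem:size}
We have $|w|\ge\prod\cosh\frac{\ell_i}2$ and $|w|\ge\prod e^{|\tau_i|/2}\sinh\frac{\ell_i}2$. In particular, only finitely many words satisfy $|w|\le R$. If $\sum|\re s_i|\le x$ and $\sum|\im s_i|\le\lambda\le\pi$, then $\re Z_w(s)\ge e^{-x/2}\cos(\lambda/2)\,|w|$.
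\end{lemma}

\begin{proof}
For the first two bounds, keep a single term of the trace: one with $\epsilon$ constant, and the one with $\epsilon_i=\operatorname{sgn}\tau_i$. A bound on $|w|$ then bounds $k$, the $\ell_i$, and the $\tau_i$, which leaves finitely many words. The last assertion follows from \eqref{eq:E}.
\end{proof}

Put $q_0=\frac18\tanh^2(\ell_0/2)$.

\begin{lemma}\label{lem:corr}
If $s$ is real and $|\E_s\epsilon_j|\le\frac12$, then $\PP_s(\epsilon_i\ne\epsilon_j)\ge q_0$ for every $i\ne j$.
\end{lemma}

\begin{proof}
The joint law $p$ of $(\epsilon_i,\epsilon_j)$ is proportional to $h_{\epsilon_i\epsilon_j}h'_{\epsilon_j\epsilon_i}$. Here $h$ and $h'$ are nonempty products of the $B(s_l)g_l$, so both have $\nu\ge\cosh^2(\ell_0/2)$. Hence $p_{+-}p_{-+}\ge\tanh^4(\ell_0/2)\,p_{++}p_{--}$. If $p_{+-}+p_{-+}\le\frac18$, the hypothesis gives $p_{++},p_{--}\ge\frac18$, and so $p_{+-}+p_{-+}\ge2q_0$.
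\end{proof}

\begin{lemma}\label{lem:vertex}
Let $s\in\R^k$, $u\in\Delta_k$, $0\le\lambda\le\pi$, and $0<a\le\frac1{10}$. If $|Z_w(s+i\lambda u)|\le aZ_w(s)$, then $\cos(\lambda/2)\le a$, and $1-u_j\le a/q_0$ for some $j$.
\end{lemma}

\begin{proof}
Let $V=\epsilon\cdot u\in[-1,1]$. The hypothesis says that $|\E_se^{i\lambda V/2}|\le a$. Since $\cos(\lambda V/2)\ge\cos(\lambda/2)$, the first assertion follows. We also have
\[
\cos(\lambda V/2)\ge1-|V|\ge\tfrac12(1-V^2)=\sum_ju_jY_j(u).
\]
So $\E_sY_j(u)\le a$ for some $j$. As $|V-\epsilon_j|=2Y_j(u)$, we get
\[
|\E_s\epsilon_j|\le|\E_se^{i\lambda\epsilon_j/2}|\le a+\pi a\le\tfrac12 .
\]
Lemma \ref{lem:corr} now gives $q_0(1-u_j)\le\E_sY_j(u)\le a$.
\end{proof}

\subsection{Balanced words}
An index $j$ is balanced exactly when $g_jg_{j+1}\cdots g_{j-1}$ has equal diagonal entries.

\begin{lemma}\label{lem:balanced}
\begin{enumerate}[\upshape(i)]
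\item There are exactly $2m_M(\ell)$ balanced one-letter words with $|w|=2\cosh\ell$.
\item For every $N$ there is $R$ such that, if $|w|>R$, $j$ is balanced, and all $s_i\ge0$, then
\[
\nu\bigl(g_jB(s_{j+1})g_{j+1}\cdots B(s_{j-1})g_{j-1}\bigr)\ge N^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A positive matrix in $SL_2(\R)$ with both diagonal entries equal to $\cosh\ell$ has the form $B(x)A(2\ell)B(-x)$. It is the translation by $2\ell$ along the right-pointing normal to $\gamma$ at $ie^x$. Let $\varphi_t$ be the geodesic flow of $X$. Since $c$ runs over both orientations, the words in question correspond to the unit normals $v$ of $\Gamma$ with $\varphi_{2\ell}v=v$.

Let $\iota$ be minus the differential of the mirror symmetry of $X$. Then $\iota\varphi_t=\varphi_{-t}\iota$, and the fixed points of $\iota$ are exactly the unit normals of $\Gamma$. For such a normal $v$, we have $\iota\varphi_\ell v=\varphi_{-\ell}v$. So $\varphi_{2\ell}v=v$ if and only if $\varphi_\ell v$ is normal to $\Gamma$. There are $2m_M(\ell)$ such vectors.

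(ii) Take $j=1$, and put $\gamma_i=g_1\cdots g_i\gamma$ for $0\le i\le k$. If a lift of $\Gamma$ separates $\gamma_{i-1}$ from $\gamma_i$, then $g_i$ factors into two letters, and we set the new variable equal to $0$. So we may assume that $\gamma_1,\dots,\gamma_{k-1}$ are all the lifts separating $\gamma_0$ from $\gamma_k$. The quantity to be estimated is $\nu(h)$, where
\[
h=A(\ell_1)B(\tau_2+s_2)A(\ell_2)\cdots B(\tau_k+s_k)A(\ell_k).
\]
Here $\tau_i$ is the signed distance along $\gamma_{i-1}$ between the feet of the perpendiculars to its two neighbors.

By the proof of (i), a lift of $\Gamma$ bisects the common perpendicular of $\gamma_0$ and $\gamma_k$ at right angles. Reflection in this lift preserves the set of all lifts, so it exchanges $\gamma_i$ and $\gamma_{k-i}$. It preserves their orientations and reverses their order. Therefore $\tau_{k+2-i}=-\tau_i$. By supermultiplicativity,
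\[
\nu(h)\ge\prod_i\cosh^2\tfrac{\ell_i}2,\qquad
\nu(h)\ge\nu\bigl(A(\ell_{i-1})B(\tau_i+s_i)A(\ell_i)\bigr)\ge e^{\tau_i}\sinh^4\tfrac{\ell_0}2 .
\]
If $\nu(h)<N^2$, these inequalities bound $k$ and the $\ell_i$, and they bound $\tau_2,\dots,\tau_k$ from above. By the antisymmetry, the $\tau_i$ are bounded from below as well. So the value of $\nu(h)$ at $s=0$ is bounded in terms of $N$ and $\ell_0$. That value is $|w|^2/4$.
\end{proof}

\end{document}
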